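\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Fa}{\mathcal{F}}
\newcommand{\Ja}{\mathcal{J}}
\newcommand{\Sa}{\mathcal{S}}

\begin{document}

\title{Polynomial time particle approximations of Mayer coefficients and branched polymers in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Mayer coefficients of a classical gas are signed sums of integrals over connected graphs, and the usual ways of computing them have a cost exponential in their order. We prove that for every repulsive pair potential, hard spheres included, they can be approximated within relative error $\epsilon$ in randomized time polynomial in the order, the dimension and $1/\epsilon$. The radius of convergence of the Mayer series can also be approximated in polynomial time. In addition we obtain a polynomial time sampler for continuum branched polymers in every dimension, a problem solved by Kenyon and Winkler in dimensions two and three. The algorithms are based on a particle system that builds trees by grafting smaller ones. Its analysis combines a duality formula, in which a whole ancestral tree is frozen, with a perturbation estimate that needs no mixing assumption.

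\medskip
\emph{Keywords}: Mayer series, hard spheres, branched polymers, approximate counting, interacting particle systems, particle Gibbs samplers.

\medskip
\emph{Mathematics Subject Classification}: 65C35, 68W20, 82B21, 82D60.
\end{abstract}

\section{Introduction}

The expansion of the pressure in powers of the activity is a basic tool of classical statistical mechanics \cite{ruelle}. For repulsive interactions its coefficients alternate in sign \cite{groeneveld}, and its convergence is limited by a singularity on the negative axis. This singularity is related to the Yang-Lee edge \cite{lai} and, on graphs, to the Lov\'asz local lemma \cite{scott}. For hard spheres, Brydges and Imbrie \cite{bi} showed that the same coefficients give the volumes of the spaces of branched polymers in two more dimensions.

The computation of cluster integrals has a long history. The diagrammatic method of Ree and Hoover \cite{ree} was carried to order ten in \cite{clisby}. Mayer sampling \cite{singh} evaluates the integrals by importance sampling, and Wheatley's recursion \cite{wheatley} replaces the list of graphs by a sum over subsets. Deterministic approximations with error bounds are developed in \cite{jmr}. In all these methods the cost grows at least exponentially with the order.

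For branched polymers, Kenyon and Winkler \cite{kw} gave efficient exact samplers in dimensions two and three. Their constructions use identities specific to these two cases, in which the associated gas is exactly solvable.

The purpose of this article is to remove the exponential cost for all repulsive potentials, and to sample branched polymers in all dimensions. As far as we know, no polynomial time algorithm was available for either task, even for hard discs or for polymers in $\RR^4$.

Both problems can be written as sums over trees with positive weights. The obstacle is that an unconstrained random tree typically has an exponentially small weight. It is natural to keep a population of trees of each size, and to build large trees from small ones. However, a population with a small sampling error could have a large effect many generations later. Bounding this effect one generation at a time gives a superpolynomial estimate, and the models have no forgetting property that would improve it.

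We bound the effect in a single step. When a branch is removed from a tree, the remainder is again a tree of the same model, so all the possible surroundings of the branch are counted by one partition function. Supermultiplicativity then compares this partition function with the one we want. A duality formula (theorem~\ref{th-dual}) turns the resulting first moment estimate (proposition~\ref{prop-mean}) into both a variance bound and a mixing bound.

\subsection{Statement of the main results}

Let $v:\RR^d\to[0,\infty]$ be an even measurable function. We set $g:=1-e^{-v}$ and assume that $\Vert g\Vert:=\int g(x)dx$ is positive and finite. The Mayer coefficients are
\begin{equation}\label{def-b}
b_n:=\frac{1}{n!}\int\ \sum_{H}\ \prod_{\{i,j\}\in H}\big(-g(x_i-x_j)\big)\ dx_2\ldots dx_n ,
\end{equation}
where $x_1=0$ and $H$ runs over the connected graphs on $[n]:=\{1,\ldots,n\}$. We write $R$ for the radius of convergence of $\sum_n b_nz^n$. Hard spheres of unit diameter correspond to $g(x)=1_{\vert x\vert<1}$.

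Costs are counted in the real arithmetic model. An arithmetic operation, a comparison, an elementary function or a uniform random variable costs one unit. The number $\Vert g\Vert$ is given. An evaluation of $g$, or a draw from the density $g/\Vert g\Vert$, is charged $O(d)$ units, which is its actual cost for hard spheres. All constants in the notation $O(\cdot)$ are absolute. In particular, they do not depend on $v$ or $d$.

\begin{theo}[Mayer coefficients]\label{th-mayer}
There is a randomized algorithm which, for any $n\geq1$ and $\epsilon,\delta\in(0,1/2)$, returns a number $\widehat b$ such that
$$
\PP\left(\vert\widehat b-b_{n+1}\vert\leq\epsilon\,\vert b_{n+1}\vert\right)\geq1-\delta,
$$
at cost $O(d\,n^6\,\epsilon^{-2}\log(1/\delta))$.
\end{theo}

\begin{cor}\label{cor-R}
With probability at least $1-\delta$, the radius $R$ can be computed within a factor $1+\epsilon$, at cost $O(d\,\epsilon^{-6}\log^6(1/\epsilon)\log(1/(\epsilon\delta)))$.
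\end{cor}

A branched polymer of order $n$ in $\RR^d$ consists of a tree on $[n]$ and points $x_1=0,x_2,\ldots,x_n$. These points satisfy $\vert x_i-x_j\vert=1$ when $\{i,j\}$ is an edge, and $\vert x_i-x_j\vert\geq1$ for all other pairs. For each tree we give the edge vectors the product of the surface measures of the unit sphere. Let $V_n$ be the total mass of the polymers of order $n$. The normalized measure is called the uniform law.

\begin{theo}[Branched polymers]\label{th-bp}
For any $d\geq3$, $n\geq1$ and $\epsilon\in(0,1/2)$, one can sample a polymer of order $n+1$ in $\RR^d$ whose law is within total variation distance $\epsilon$ of the uniform law, at cost $O(d\,n^6\log(1/\epsilon))$. The volume $V_{n+1}$ can be approximated with the accuracy and the cost stated in theorem~\ref{th-mayer}.
\end{theo}

These results come from a general statement about weighted trees. Consider a weight $w$ on plane trees whose edges carry independent random marks. Let $Z_n$ be the total weight of the trees with $n$ edges, and $\eta_n$ the corresponding probability measure. We use two conditions, stated precisely in section~\ref{sec-H}:
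\begin{itemize}
\item $(H_1)$: the weight of a tree is at most the weight of any branch times the weight of the remainder;
\item $(H_2)$: the sequence $Z_n$ is supermultiplicative and $Z_1=1$.
\end{itemize}
In section~\ref{sec-part} we define a system with $N$ particles in each of $n(n+1)/2$ populations. It provides an estimate $Z^N_n$ of $Z_n$ and a Markov transition $\KK$ on trees with positive weight.

\begin{theo}\label{th-gen}
Assume $(H_1)$ and $(H_2)$, and let $N\geq12n^2$. Then
\begin{equation}\label{eq-var}
\EE(Z^N_n)=Z_n\qquad\mbox{and}\qquad \mathrm{Var}\left(Z^N_n/Z_n\right)\leq 8n^2/N .
\end{equation}
The transition $\KK$ is reversible with respect to $\eta_n$. For every $t\geq1$ and every tree $x$ with $n$ edges and $w(x)>0$, we have
\begin{equation}\label{eq-mix}
\Vert\delta_x\KK^t-\eta_n\Vert_{\rm tv}\leq(9n^2/N)^t .
\end{equation}
\end{theo}

Theorem~\ref{th-gen} is proved in section~\ref{sec-gibbs}, and the other three statements in section~\ref{sec-final}.

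\subsection{Illustrations and comments}

\subsubsection{Some examples}

The proof of theorem~\ref{th-mayer} uses the space $\RR^d$ only through its group law and its invariant measure. It applies without change to a unimodular group on which these operations can be carried out, with pair function $g(x^{-1}y)$ and $g(x)=g(x^{-1})$. This covers repulsive lattice gases. Taking the group of rigid motions, it also covers hard bodies of arbitrary shape. The numbers of draws and of evaluations of $g$ do not depend on the group.

For comparison, draw a uniform labelled tree with $n$ edges and independent unit edge vectors in $\RR^3$. By the volume formula of \cite{bi,kw}, the result is a polymer with probability $(n+1)2^{-n}$. So plain rejection sampling is already exponentially slow in the solvable case.

\subsubsection{Practical aspects and limitations}

The algorithms need no tuning and no preliminary estimate of the partition functions. We have not tried to optimize the exponent $6$.

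Three limitations should be noted. The virial coefficients are polynomials in the $b_n$ with large cancellations, and theorem~\ref{th-mayer} does not approximate them in relative error. Repulsion is essential, since it makes the tree weights positive and gives $(H_1)$. Finally, unlike the samplers of \cite{kw}, ours is not exact, although its error decreases geometrically with the running time.

\subsubsection{Comparisons with other particle methods}

Particle Gibbs samplers and their extended target distributions are due to Andrieu, Doucet and Holenstein \cite{adh}. Their formulation as a duality between a weighted particle system and a system with a frozen ancestral line is developed in \cite{dkp}, and in continuous time in \cite{ad}. Theorem~\ref{th-dual} is a version of this technique for tree-shaped ancestries. The use of a second frozen ancestry to obtain a minorization comes from \cite{alv}.

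Particle methods that merge independent populations along a fixed tree are studied in \cite{dac,kcj}. Here the merging tree is itself random, and all its possible shapes are explored together, as in a parsing table.

Reusing samples across such a table is the idea behind the approximation schemes for tree automata \cite{acjr} and context-free grammars \cite{mdc}, which improved on the quasi-polynomial method of \cite{gore}. The variance analysis of \cite{mdc} is also organized by the parts that two derivations have in common. In our setting the constraints link distant parts of a tree, and the role of the grammar is taken by $(H_1)$ and $(H_2)$.

\section{Some preliminary results}

\subsection{Basic notation}

We write $\mu(f)=\int f\,d\mu$, and $f\cdot\mu$ for the measure with density $f$ with respect to $\mu$. The distance $\Vert\mu-\nu\Vert_{\rm tv}$ is the supremum of $\vert\mu(A)-\nu(A)\vert$ over measurable sets $A$.

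Let $\TT_m$ be the set of rooted plane trees with $m$ edges, each edge carrying a mark in $\RR^d$. The set $\TT_0$ consists of the one-vertex tree $o$. The \emph{shape} of a tree is obtained by forgetting its marks. For a vertex $u$, we denote by $k_u$ its number of children and by $p_u$ the sum of the marks between the root and $u$.

Fix a probability measure $M$ on $\RR^d$. The reference measure $\lambda_m$ on $\TT_m$ gives mass one to each shape and makes the marks independent with law $M$.

The notation $I=(a,b]$ refers to an interval of integers, with length $\vert I\vert=b-a$. For $c\in I$ we set
$$
I^c_-:=(a,c-1]\qquad\mbox{and}\qquad I^c_+:=(c,b].
$$

\subsection{Grafting and pruning}

Given two trees $x',x''$ and a mark $y$, let $x'\oplus_y x''$ be the tree obtained by making the root of $x''$ the last child of the root of $x'$, through an edge marked $y$. Every tree other than $o$ has exactly one such decomposition. We write $\mu'\oplus\mu''$ for the image of $\mu'\otimes M\otimes\mu''$ under this map. Thus
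$$
\lambda_m=\sum_{1\leq c\leq m}\lambda_{c-1}\oplus\lambda_{m-c}.
$$

\begin{defi}
Let $u$ be a vertex of $x$ and let $1\leq i\leq k_u$. The tree formed by $u$, its first $i$ children and all their descendants is called a branch of $x$. Pruning this branch means deleting its edges and all its vertices except $u$.
\end{defi}

Number the edges of $x\in\TT_m$ from $1$ to $m$ in depth-first order. The edges of a branch rooted at $u$ form an interval $(a,b]$, where $a$ is the number of the edge from the parent of $u$ to $u$, or $a=0$ if $u$ is the root. Let $\Ja(x)$ be the set of these intervals, and $x_J$ the branch with interval $J$. There are exactly $m$ branches.

The branches of $x=x'\oplus_y x''$ are $x$ itself, the branches of $x'$ and the branches of $x''$. If the new edge has number $c$, then $x'$ and $x''$ occupy $(0,c-1]$ and $(c,m]$.

\begin{lem}\label{lem-prune}
Fix pairwise disjoint nonempty intervals $J_1,\ldots,J_r\subset(0,m]$. If they all belong to $\Ja(x)$, the corresponding branches can be pruned one after another, leaving a tree $x^\circ$. On this set of trees, the map $x\mapsto(x^\circ,x_{J_1},\ldots,x_{J_r})$ is one-to-one.
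\end{lem}

\begin{proof}
A branch that contains an edge contains all the edges below it, and two branches with the same root are nested. Hence pruning one of the given branches leaves each of the others intact and still a branch.

To recover $x$, restore the branches from left to right. When we reach $J_s=(a,b]$, the first $a$ edges are already those of $x$. The branch must then be attached, before the existing children, at the lower end of edge $a$, or at the root if $a=0$.
\end{proof}

\section{Feynman-Kac measures on trees}

\subsection{Some regularity conditions}\label{sec-H}

Let $w$ be a measurable function on trees, with values in $[0,1]$ and $w(o)=1$. We set
$$
\gamma_m:=w\cdot\lambda_m,\qquad Z_m:=\gamma_m(1),\qquad\eta_m:=\gamma_m/Z_m .
$$
Our two conditions are the following.
\begin{itemize}
\item[$(H_1)$] If $x^\circ$ is obtained from $x$ by pruning a branch $z$, then $w(x)\leq w(x^\circ)\,w(z)$.
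\item[$(H_2)$] We have $Z_1=1$, and $Z_jZ_k\leq Z_{j+k}$ for all $j,k\geq0$.
\end{itemize}
Under $(H_2)$ the sequence $Z_m$ is nondecreasing.

Let $x=x'\oplus_yx''$. Pruning $x''$ and then $x'$, whenever they differ from $o$, shows that $w(x)\leq w(x')w(x'')$ under $(H_1)$. We can therefore define a potential function by
$$
G(x):=\frac{w(x)}{w(x')\,w(x'')}\in[0,1],
$$
with $G(x)=0$ when the denominator vanishes. In all cases $w(x)=G(x)w(x')w(x'')$. By induction we obtain the product formula
\begin{equation}\label{eq-prod}
w(x)=\prod_{J\in\Ja(x)}G(x_J).
\end{equation}

We also need reference measures in which some branches are prescribed. Let $\Sa=(J_s,z_s)_s$ be a finite family of pairwise disjoint nonempty intervals $J_s\subset(0,m]$ and trees $z_s\in\TT_{\vert J_s\vert}$. The measure $\lambda_m^{\Sa}$ gives mass one to each shape in which every $J_s$ is the interval of a branch with the shape of $z_s$. On that branch the marks are those of $z_s$. The other marks are independent with law $M$. For the empty family this is $\lambda_m$.

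\begin{lem}\label{lem-context}
Under $(H_1)$ we have
$$
\lambda_m^{\Sa}(w)\leq Z_{m-\sum_s\vert J_s\vert}\ \prod_s w(z_s).
$$
\end{lem}

\begin{proof}
Repeated use of $(H_1)$ gives $w(x)\leq w(x^\circ)\prod_sw(z_s)$. By lemma~\ref{lem-prune}, distinct shapes of $x$ give distinct shapes of $x^\circ$. The marks of $x^\circ$ are exactly the free marks of $x$. So the image of $\lambda_m^{\Sa}$ under $x\mapsto x^\circ$ is at most $\lambda_{m-\sum_s\vert J_s\vert}$.
\end{proof}

\subsection{Mayer trees}

Take $M(dy)=g(y)dy/\Vert g\Vert$. Let $\prec$ be the breadth-first order on the vertices of a plane tree: first by depth, then from left to right. Let $\Pi(x)$ be the set of pairs $(u,u')$ such that
$$
\mathrm{parent}(u')\prec u\prec u'.
$$
We define
\begin{equation}\label{w-mayer}
w(x):=\prod_u\frac1{k_u!}\ \prod_{(u,u')\in\Pi(x)}\big(1-g(p_u-p_{u'})\big).
\end{equation}

\begin{prop}\label{prop-mayer}
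The weight \eqref{w-mayer} satisfies $(H_1)$ and $(H_2)$. For every $n\geq0$,
\begin{equation}\label{eq-penrose}
(n+1)\,b_{n+1}=(-\Vert g\Vert)^n\,Z_n .
\end{equation}
\end{prop}

Formula \eqref{eq-penrose} is a form of the tree identity of Penrose \cite{penrose67}. It is checked in the appendix. Inequalities of the type $(H_2)$ for Mayer coefficients are also classical, see \cite{penrose63}.

\begin{proof}[Proof of $(H_1)$ and $(H_2)$]
Let $z$ be a branch of $x$ and $x^\circ$ the remainder. On each of these two trees, the breadth-first order and the parent map are the restrictions of those of $x$. Hence $\Pi(z)$ and $\Pi(x^\circ)$ are subsets of $\Pi(x)$. They are disjoint, because the two trees share only one vertex. The differences $p_u-p_{u'}$ are unchanged, and all the factors in \eqref{w-mayer} lie in $[0,1]$. At the common vertex we use $k!\geq i!\,(k-i)!$. This proves $(H_1)$.

A single edge has weight one, so $Z_1=1$. Given $x\in\TT_j$ and $z\in\TT_k$, identify the root of $z$ with the last vertex $\ell$ of $x$ in breadth-first order. This vertex has no children in $x$ and has maximal depth. In the new tree, all the vertices of $x$ come first in the order $\prec$.

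Consider a pair $(u,u')$ of the new set $\Pi$. If $u'$ belongs to $x$, so does $u$. Otherwise $\ell\preceq\mathrm{parent}(u')\prec u$, so both vertices belong to $z$. The new set is therefore $\Pi(x)\cup\Pi(z)$, and the new weight is $w(x)w(z)$. For fixed $j$ and $k$ the construction is one-to-one on shapes and keeps all the marks. Integration gives $Z_jZ_k\leq Z_{j+k}$.
\end{proof}

\subsection{Branched polymers}

Now let $d\geq3$, and let $M$ be the uniform law on the unit sphere of $\RR^d$, whose area we denote by $\sigma_d$. We define
\begin{equation}\label{w-bp}
w(x):=\prod_u\frac1{k_u!}\ \prod_{\{u,u'\}}1_{\vert p_u-p_{u'}\vert\geq1},
\end{equation}
where the second product runs over the pairs of distinct, non-adjacent vertices.

We use the dimensional reduction theorem of Brydges and Imbrie \cite{bi}, in the following form. If $b_n$ are the coefficients \eqref{def-b} for hard spheres of unit diameter in $\RR^{d-2}$, then
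\begin{equation}\label{eq-bi}
V_n=(2\pi)^{n-1}\,n!\,\vert b_n\vert\qquad\mbox{for all }n\geq1.
\end{equation}

\begin{prop}\label{prop-bp}
The weight \eqref{w-bp} satisfies $(H_1)$ and $(H_2)$, and $V_{n+1}=\sigma_d^n\,n!\,Z_n$. If we draw a tree from $\eta_n$, label its root $1$, and label its other vertices uniformly at random by $2,\ldots,n+1$, we obtain a uniform branched polymer.
\end{prop}

\begin{proof}
A labelled tree rooted at $1$ has $\prod_uk_u!$ plane orderings, and each plane tree has $n!$ labellings with root $1$. This gives the volume formula and the last assertion.

Condition $(H_1)$ holds because a branch and its remainder involve disjoint sets of constraints, all of which are constraints of the whole tree. The factorials are handled as before.

The unit ball of $\RR^{d-2}$ has volume $\sigma_d/(2\pi)$. Comparing \eqref{eq-bi} with \eqref{eq-penrose}, we see that $Z_n$ equals the partition function of the Mayer trees for hard spheres in $\RR^{d-2}$. So $(H_2)$ follows from proposition~\ref{prop-mayer}.
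\end{proof}

\section{Interacting genetic type particle systems}\label{sec-part}

\subsection{Populations indexed by intervals}

From now on $n\geq1$ is fixed and $(H_1)$, $(H_2)$ are in force. To each nonempty interval $I\subset(0,n]$ we attach $N$ particles, indexed by pairs $(I,i)$ with $i\in[N]$. Each has a tree $X_I^i\in\TT_{\vert I\vert}$ and a weight $W_I^i\geq0$. To an empty interval we attach a single deterministic particle, with tree $o$ and weight one. We write
$$
\gamma_I^N:=\sum_iW_I^i\,\delta_{X_I^i}\qquad\mbox{and}\qquad Z_I^N:=\gamma_I^N(1).
$$

The populations are generated in order of increasing length. For a nonempty $I$, set
$$
S_I:=\sum_{c\in I}Z^N_{I^c_-}\,Z^N_{I^c_+}.
$$
The state of particle $(I,i)$ is a quadruple $\xi_I^i=(c,\alpha,y,\beta)$. It specifies a splitting point $c\in I$, two parents $(I_-^c,\alpha)$ and $(I_+^c,\beta)$, and a mark $y$. Given all the shorter populations, the states attached to the intervals of a given length are independent, and $\xi_I^i$ has law
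\begin{equation}\label{eq-Phi}
\Phi_I(c,\alpha,dy,\beta):=S_I^{-1}\ W^\alpha_{I^c_-}\ W^\beta_{I^c_+}\ M(dy).
\end{equation}
When $S_I=0$, we use any fixed law in place of \eqref{eq-Phi}. Finally we put
\begin{equation}\label{eq-W}
X_I^i:=X^\alpha_{I^c_-}\oplus_yX^\beta_{I^c_+}\qquad\mbox{and}\qquad W_I^i:=\frac1N\,S_I\,G(X_I^i).
\end{equation}

We write $\xi$ for the collection of all the states. For the full interval we abbreviate $X^k:=X^k_{(0,n]}$, $W^k:=W^k_{(0,n]}$ and $Z^N_n:=Z^N_{(0,n]}$.

Intervals of the same length have separate populations. As a result, the two parents of a particle always come from independent populations.

\subsection{Particle models with frozen ancestral trees}

Start from particle $((0,n],k)$ and follow its parents recursively, ignoring empty intervals. If $X^k=x$, we meet exactly one particle $(J,k_J)$ for each $J\in\Ja(x)$, and its tree is $x_J$. We call
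$$
A(k):=(x,\mathbf{k}),\qquad \mathbf{k}=(k_J)_{J}\in[N]^{\Ja(x)},
$$
the \emph{ancestral tree} of $k$. Conversely, any pair $(x,\mathbf k)$ specifies $n$ particles and their states. Two such pairs are called disjoint if they have no particle in common.

\begin{defi}
Let $\Fa$ be a family of at most two disjoint pairs $(x,\mathbf k)$ with $w(x)>0$. Under $\PP^{\Fa}$, the particles specified by $\Fa$ are frozen at their prescribed states, and all the other states are drawn according to \eqref{eq-Phi}. All trees and weights are computed by \eqref{eq-W}.
\end{defi}

The empty family gives the original system. The tree of a frozen particle is deterministic, and has positive weight $w$ by $(H_1)$. By induction on the length, the random weight $W_I^i$ of a frozen particle is positive as well.

The conditional law of a population depends only on the populations of its subintervals. Therefore, under any $\PP^{\Fa}$,
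\begin{equation}\label{eq-indep}
\gamma^N_{I^c_-}\ \mbox{ and }\ \gamma^N_{I^c_+}\ \mbox{ are independent, for all }I\mbox{ and }c\in I .
\end{equation}

\begin{defi}
The transition $\KK$ from a tree $x\in\TT_n$ with $w(x)>0$ is defined as follows. Choose $\mathbf k$ uniformly in $[N]^{\Ja(x)}$, run the system with $(x,\mathbf k)$ frozen, and return $X^l$ with probability $W^l/Z_n^N$.
\end{defi}

The returned tree satisfies $G(X^l)>0$, so it has positive weight.

\section{Perturbation analysis}

This section measures the effect of the frozen particles on the mean of the system. The estimate is uniform over the frozen trees, however atypical they are.

\begin{prop}\label{prop-mean}
Let $N\geq12n^2$, and let $F\leq2n$ be the number of particles frozen by $\Fa$. For every interval $I\subset(0,n]$,
\begin{equation}\label{eq-mean}
\EE^{\Fa}(Z_I^N)\leq Z_{\vert I\vert}\,(1+4n/N)^F .
\end{equation}
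\end{prop}

We first expand the mean measures $\Gamma_I:=\EE^{\Fa}(\gamma_I^N)$. For a frozen particle $s$, let $J_s$ be its interval and $z_s$ its tree, and put
$$
a_s:=\EE^{\Fa}(S_{J_s})/N .
$$
Call a set $\Sa$ of frozen particles \emph{admissible for $I$} if their intervals are pairwise disjoint and contained in $I$. The empty set is admissible. We write $\lambda_I^{\Sa}$ for the measure of section~\ref{sec-H} associated with $(J_s,z_s)_{s\in\Sa}$, the edges now being numbered by $I$.

\begin{lem}\label{lem-exp}
For every $I$,
\begin{equation}\label{eq-exp}
\Gamma_I\ \leq\ \sum_{\Sa\ \mathrm{admissible\ for}\ I}\ \Big(\prod_{s\in\Sa}\frac{a_s}{w(z_s)}\Big)\ w\cdot\lambda_I^{\Sa}.
\end{equation}
\end{lem}

\begin{proof}
For an empty interval both sides equal $\delta_o$. Let $I$ be nonempty, and assume the result for shorter intervals.

By \eqref{eq-Phi} and \eqref{eq-W}, the conditional mean of $W_I^i\delta_{X_I^i}$ for a particle that is not frozen is
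$$
\frac1N\ G\cdot\sum_{c\in I}\gamma^N_{I^c_-}\oplus\gamma^N_{I^c_+}.
$$
This also holds when $S_I=0$. There are at most $N$ such particles. A frozen particle $s$ of this population contributes at most $S_I\,\delta_{z_s}/N$, since $G\leq1$. Taking expectations and using \eqref{eq-indep}, we get
\begin{equation}\label{eq-rec}
\Gamma_I\ \leq\ G\cdot\sum_{c\in I}\Gamma_{I^c_-}\oplus\Gamma_{I^c_+}\ +\sum_{s:\,J_s=I}a_s\,\delta_{z_s}.
\end{equation}

The second sum in \eqref{eq-rec} is the part of \eqref{eq-exp} given by the sets $\Sa=\{s\}$ with $J_s=I$. Indeed, for these sets $\lambda_I^{\Sa}=\delta_{z_s}$.

Every other admissible set contains only proper subintervals of $I$. A proper branch of $x'\oplus_yx''$ is a branch of $x'$ or of $x''$, so for such a set
$$
\lambda_I^{\Sa}=\sum_{c\in I\setminus\bigcup_{s\in\Sa}J_s}\lambda_{I^c_-}^{\Sa_-}\oplus\lambda_{I^c_+}^{\Sa_+}.
$$
Here $\Sa_-$ and $\Sa_+$ consist of the elements of $\Sa$ whose intervals lie to the left and to the right of $c$. Insert the induction hypothesis in the first sum of \eqref{eq-rec} and use $G(x)w(x')w(x'')=w(x)$. By the last display, the result is exactly the sum of the remaining terms of \eqref{eq-exp}.
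\end{proof}

\begin{proof}[Proof of proposition~\ref{prop-mean}]
Note first that $(1+4n/N)^F\leq e^{8n^2/N}\leq e^{2/3}<2$. We argue by induction on $m=\vert I\vert$, the case $m=0$ being trivial.

Let $s$ be a frozen particle with $J_s\subset I$, and set $j=\vert J_s\vert$. The sum $S_{J_s}$ involves only intervals shorter than $I$. By \eqref{eq-indep}, the induction hypothesis and $(H_2)$,
$$
a_s\leq\frac1N\sum_{1\leq c\leq j}(2Z_{c-1})(2Z_{j-c})\leq\frac{4j}N\,Z_{j-1}\leq\frac{4n}N\,Z_j .
$$
Now take total masses in \eqref{eq-exp}. The factors $w(z_s)$ cancel against those of lemma~\ref{lem-context}, and we obtain
$$
\Gamma_I(1)\leq\sum_{\Sa}\Big(\frac{4n}N\Big)^{\vert\Sa\vert}\ Z_{m-\sum_{s\in\Sa}\vert J_s\vert}\ \prod_{s\in\Sa}Z_{\vert J_s\vert}\ \leq\ Z_m\sum_{\Sa}\Big(\frac{4n}N\Big)^{\vert\Sa\vert}.
$$
The second inequality is again $(H_2)$. The sets $\Sa$ are subsets of a set with $F$ elements, so the last sum is at most $(1+4n/N)^F$.
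\end{proof}

\section{A duality formula}

\subsection{Size-biased particle systems}

The next theorem says that selecting a final particle according to its weight has the same effect as drawing a tree from $\gamma_n$ and freezing it.

\begin{theo}[Duality formula]\label{th-dual}
Let $\Fa$ be empty or consist of one frozen ancestral tree. For every measurable function $f\geq0$,
\begin{equation}\label{eq-dual}
\EE^{\Fa}\Big[\sum_{k}W^k\,f(A(k),\xi)\Big]=\int\gamma_n(dx)\ \frac1{N^n}\sum_{\mathbf k}\ \EE^{\Fa\cup\{(x,\mathbf k)\}}\big[f((x,\mathbf k),\xi)\big].
\end{equation}
On the left the sum runs over the $k\in[N]$ with $A(k)$ disjoint from $\Fa$. On the right it runs over the $\mathbf k\in[N]^{\Ja(x)}$ with $(x,\mathbf k)$ disjoint from $\Fa$.
\end{theo}

\begin{proof}
The law $\PP^{\Fa}$ is the product of the kernels $\Phi_I(d\xi_I^i)$ over the particles that are not frozen. Split the left side of \eqref{eq-dual} according to the shape of $x=X^k$ and the indices $\mathbf k$ of its ancestral tree. These data prescribe the discrete components of the $n$ states $\xi_J^{k_J}$, $J\in\Ja(x)$. Their marks $y_J$ are the marks of $x$. We isolate the factor
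\begin{equation}\label{eq-factor}
W^k\prod_{J\in\Ja(x)}\Phi_J(d\xi_J^{k_J}).
\end{equation}

Suppose that $w(x)>0$. Then all the $G(x_J)$ are positive by \eqref{eq-prod}. By induction on the length, so are all the $S_J$ and $W_J^{k_J}$. In \eqref{eq-factor}, each weight $W_J^{k_J}$ occurs exactly once: as $W^k$ when $J=(0,n]$, and otherwise as the weight of a parent in \eqref{eq-Phi}. Each $S_J$ occurs once in a denominator. By \eqref{eq-W} and \eqref{eq-prod}, the factor \eqref{eq-factor} equals
\begin{equation}\label{eq-tel}
\prod_{J\in\Ja(x)}\frac{W_J^{k_J}}{S_J}\,M(dy_J)=\frac{w(x)}{N^n}\prod_{J\in\Ja(x)}M(dy_J).
\end{equation}

Suppose that $w(x)=0$. Then some $W_J^{k_J}$ vanishes, and we take a maximal such $J$. If $J=(0,n]$, then $W^k=0$. Otherwise $(J,k_J)$ is a parent of a particle of the ancestral tree with positive weight. The kernel of that particle is given by \eqref{eq-Phi}, and it vanishes at the prescribed state. In both cases \eqref{eq-factor} is zero, as is the right side of \eqref{eq-tel}.

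The right side of \eqref{eq-tel} does not depend on the other particles. The product of the remaining kernels is $\PP^{\Fa\cup\{(x,\mathbf k)\}}$. Integrating, and summing over shapes and indices, gives \eqref{eq-dual}.
\end{proof}

\subsection{Variance estimates and particle Gibbs samplers}\label{sec-gibbs}

\begin{proof}[Proof of theorem~\ref{th-gen}]
Take $\Fa=\emptyset$ in \eqref{eq-dual}. The choice $f=1$ gives $\EE(Z_n^N)=Z_n$. The choice $f=Z_n^N$, together with proposition~\ref{prop-mean} for $F=n$, gives
$$
\EE\big((Z_n^N)^2\big)\leq Z_n^2\,e^{4n^2/N}\leq Z_n^2\,(1+8n^2/N).
$$
This proves \eqref{eq-var}.

Consider the probability measure $\PP(d\xi)\,W^k/Z_n$ on pairs $(\xi,k)$. By \eqref{eq-dual}, under this measure $X^k$ has law $\eta_n$ and the indices of $A(k)$ are uniform. Given $A(k)$, the system is the one with $A(k)$ frozen. On the other hand, given $\xi$, the index $k$ has law $W^k/Z_n^N$. Draw a second index $l$ from this law, independently of $k$ given $\xi$. Then $(X^k,X^l)$ has law $\eta_n(dx)\KK(x,dx')$, and this pair is exchangeable. So $\KK$ is reversible.

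Next fix $x$ with $w(x)>0$, indices $\mathbf k$, and a function $h\geq0$. Put $\Fa=\{(x,\mathbf k)\}$. We keep only the final particles whose ancestral trees are disjoint from $\Fa$, and apply \eqref{eq-dual}:
$$
\EE^{\Fa}\Big[\sum_{l\in[N]}\frac{W^l}{Z_n^N}\,h(X^l)\Big]\ \geq\ \int\gamma_n(dx')\,h(x')\ \frac1{N^n}\sum_{\mathbf l}\EE^{\Fa\cup\{(x',\mathbf l)\}}\Big[\frac1{Z_n^N}\Big].
$$
For each $x'$, at least $(N-1)^n$ choices of $\mathbf l$ are disjoint from $\Fa$. By Jensen's inequality and proposition~\ref{prop-mean} for $F=2n$, each expectation on the right is at least $e^{-8n^2/N}/Z_n$. Averaging over $\mathbf k$, we find
$$
\KK(h)(x)\geq(1-1/N)^n\,e^{-8n^2/N}\,\eta_n(h)\geq(1-9n^2/N)\,\eta_n(h).
$$
Hence $\KK$ contracts total variation distances by the factor $9n^2/N$. Since $\eta_n$ is invariant, \eqref{eq-mix} follows.
\end{proof}

\subsection{Complexity estimates}\label{sec-final}

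We first bound the cost of one run, frozen or not, for the weights \eqref{w-mayer} and \eqref{w-bp}. There are $O(n^2)$ populations of $N$ particles. For each population we prepare an alias table for its weights, at cost $O(N)$. A state is then drawn from \eqref{eq-Phi} at cost $O(n+d)$: we choose $c$, then the two parents, then the mark. Building the tree and evaluating $G$ involves $O(n^2)$ pairs of vertices and costs $O(dn^2)$. One run therefore costs
\begin{equation}\label{eq-cost}
O(d\,n^4N).
\end{equation}

\begin{proof}[Proof of theorem~\ref{th-mayer}]
Use the weight \eqref{w-mayer} and take $N=\lceil32n^2/\epsilon^2\rceil$. By \eqref{eq-var} and Chebyshev's inequality, $\vert Z_n^N-Z_n\vert\leq\epsilon Z_n$ with probability at least $3/4$. The median of $O(\log(1/\delta))$ independent runs has this accuracy with probability at least $1-\delta$. We multiply it by $(-\Vert g\Vert)^n/(n+1)$ and conclude by \eqref{eq-penrose} and \eqref{eq-cost}.
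\end{proof}

\begin{proof}[Proof of theorem~\ref{th-bp}]
Use the weight \eqref{w-bp} and take $N=18n^2$. Start from the path with $n$ edges all marked by the same unit vector, which has weight one. By \eqref{eq-mix}, after $\lceil\log_2(1/\epsilon)\rceil$ steps of $\KK$ the law of the tree is within $\epsilon$ of $\eta_n$. We label it as in proposition~\ref{prop-bp}. The cost is given by \eqref{eq-cost}. The volume $V_{n+1}=\sigma_d^nn!Z_n$ is estimated as in the previous proof.
\end{proof}

For the radius of convergence we need a rate in Fekete's lemma. Under $(H_2)$ the limit $\rho:=\lim Z_m^{1/m}$ exists and equals $\sup_mZ_m^{1/m}$. It is finite because there are at most $4^m$ shapes.

\begin{lem}\label{lem-rho}
For $n\geq6$, set $\rho_n:=\max_{n/4\leq m\leq n}Z_m^{1/m}$. Then $\rho_n\leq\rho\leq(32n^2)^{4/n}\rho_n$.
\end{lem}

The proof, given in the appendix, follows the cutting argument used for lattice trees in \cite{jvr}.

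\begin{proof}[Proof of corollary~\ref{cor-R}]
By \eqref{eq-penrose} we have $R=1/(\Vert g\Vert\rho)$. Choose $n=O(\epsilon^{-1}\log(1/\epsilon))$ with $n\geq6$ and $(64n^2)^{4/n}\leq1+\epsilon$, and take $N=128n^2$.

The populations of the subintervals of $(0,m]$ form the particle system with horizon $m$. So by \eqref{eq-var}, each $Z^N_{(0,m]}$ is within a factor $2$ of $Z_m$ with probability at least $3/4$. The medians of $O(\log(n/\delta))$ runs have this accuracy for all $m\leq n$ simultaneously, with probability at least $1-\delta$. They determine $\rho_n$ within a factor $2^{4/n}$. By lemma~\ref{lem-rho}, they determine $\rho$ and $R$ within a factor $1+\epsilon$. The total cost is $O(dn^6\log(n/\delta))$.
\end{proof}

\section*{Appendix}

\subsection*{Proof of \eqref{eq-penrose}}

We use the breadth-first partition of connected graphs, as in \cite{spencer}. Explore a connected graph $H$ on $[n+1]$ from vertex $1$. Vertices are processed in their order of discovery, and the undiscovered neighbours of the current vertex are discovered in increasing order of their labels. This produces a spanning tree $T$. We view $T$ as a plane tree with children ordered by label, so that the order of discovery is $\prec$.

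Let $u\prec u'$ be two vertices not adjacent in $T$. Adding the edge $\{u,u'\}$ leaves the exploration unchanged exactly when $u'$ has already been discovered at the time $u$ is processed. This means that $\mathrm{parent}(u')\prec u$. Hence the graphs whose exploration yields $T$ are those with $T\subset H\subset T\cup\Pi(T)$. Summing over them gives
$$
\sum_H\prod_{\{i,j\}\in H}\big(-g(x_i-x_j)\big)=(-1)^n\sum_T\ \prod_{\{i,j\}\in T}g(x_i-x_j)\prod_{(i,j)\in\Pi(T)}\big(1-g(x_i-x_j)\big).
$$
For each $T$, take the edge increments as integration variables. The first product on the right then becomes $\Vert g\Vert^nM^{\otimes n}$, and the integral depends only on the plane shape of $T$. A given shape has $n!/\prod_uk_u!$ labellings with root $1$ that increase along each set of siblings. We obtain $(n+1)!\,b_{n+1}=(-\Vert g\Vert)^n\,n!\,Z_n$. \hfill$\square$

\subsection*{Proof of lemma~\ref{lem-rho}}

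Only the upper bound needs a proof. Let $x\in\TT_L$ with $L\geq6$. Starting from $x$, replace the current branch $x'\oplus_yx''$ by the larger of $x'$ and $x''$, until it has at most $2L/3$ edges. The branch we reach has more than $L/3-1/2\geq L/4$ edges. Thus $\Ja(x)$ contains an interval $J$ with $L/4\leq\vert J\vert\leq3L/4$.

For a fixed $J$, integrate lemma~\ref{lem-context} over the prescribed branch with respect to $\lambda_{\vert J\vert}$. This shows that the trees with $J\in\Ja(x)$ have total weight at most $Z_{\vert J\vert}Z_{L-\vert J\vert}$. There are at most $L^2$ intervals, so
\begin{equation}\label{eq-cut}
Z_L\leq L^2\max_{L/4\leq j\leq3L/4}Z_jZ_{L-j}.
\end{equation}

Put $r:=(32n^2)^{4/n}\rho_n$. For $n/4\leq m\leq n$ we have $Z_m\leq r^m/(32m^2)$. We extend this bound to all $L>n$ by induction. In \eqref{eq-cut}, both $j$ and $L-j$ lie in $[n/4,L)$, and $j(L-j)\geq3L^2/16$. Therefore
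$$
Z_L\leq L^2\,\Big(\frac{16}{3}\Big)^2\frac{r^L}{32^2L^4}\leq\frac{r^L}{32L^2}.
$$
Letting $L\to\infty$ gives $\rho\leq r$. \hfill$\square$

\end{document}
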